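\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{RMQ}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent{\em Proof of #1}.}
\newcommand{\fin}{\hfill$\square$}

\begin{document}
\title{The Ginzburg criterion for Kac spin glasses in dimensions one, two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the width of the critical region for the Ising spin glass with
Gaussian couplings of range $W$ on a torus with $N$ sites, in dimension
$d\leq3$. For $\beta<1$ and $W\to\infty$, the spin glass susceptibility is
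asymptotic to its mean-field value $1/(1-\beta^2)$ if and only if
$1-\beta^2\gg\max\{W^{-2d/(6-d)},N^{-1/3}\}$. It is negligible compared with
that value if and only if $1-\beta^2$ is much smaller than this scale. This
is the Ginzburg criterion predicted by the cubic field theory, whose upper
critical dimension is six. All estimates are uniform in the volume.
\end{abstract}

\section{Introduction and notations}

In the Sherrington--Kirkpatrick (SK) model with $N$ spins, the spin glass
susceptibility follows the law $1/(1-\beta^2)$ until $1-\beta^2$ is of order
$N^{-1/3}$. For a lattice spin glass \cite{EA} whose interactions have a long
but finite range $W$, the same law is expected to hold outside a critical
region which does not shrink with the volume. Harris, Lubensky and Chen
\cite{HLC} argued in 1976 that the transition is governed by a cubic field
theory with upper critical dimension six. Power counting in that theory, known
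as the Ginzburg criterion, gives a critical region of width $W^{-2d/(6-d)}$ in
low dimension $d$. For a ferromagnet the corresponding width is
$W^{-2d/(4-d)}$.

The rigorous theory of these Kac spin glasses concerns fixed temperatures.
Fr\"ohlich and Zegarlinski \cite{FZ} treated sufficiently small $\beta$.
Bovier \cite{Bov} and Guerra and Toninelli \cite{GT} studied the free energy
as $W\to\infty$, and Franz and Toninelli \cite{FT1} proved that it converges
to the SK value at every temperature; see also their field-theoretic
discussion \cite{FT2}. Pei \cite{Pei} recently bounded the susceptibility on
graphs of large degree for $\beta^2<\frac12\log3$, in mean-field units.
Results which resolve the critical region exist for the SK model itself:
see Talagrand \cite[Section 11.7]{Tal}, Dey and Kang \cite{DK}, Du and Huang
\cite{DH} and Tierz \cite{Tie}. The sharp critical estimates of \cite{DH} use
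the orthogonal invariance of the couplings, which is lost on a lattice. To our
knowledge, the predicted width had not been established for a Kac spin glass
in any dimension. We establish it here for $d=1,2,3$.

Let $d\leq3$, let $2\leq W\leq L$ be integers, and put $\T=(\Z/L\Z)^d$ and
$N=L^d$. Let $p$ be a symmetric probability on $\T$, supported in
$\{|x|_\infty\leq W\}$. We write $P$ for convolution by $p$, $p_n$ for the
$n$-th convolution power, and $p_{xy}=p(x-y)$. We assume that the Fourier
transform $\hat p$ is nonnegative and that, for some $K\geq1$,
\begin{equation}\label{H}
K^{-1}\leq V_n\,p_n(0)\leq K\quad(n\geq1),\qquad\text{where}\quad
V_n=\min\{W\sqrt n,L\}^d .
\end{equation}
Thus $0\preceq P\preceq I$, $p_n(x)\leq p_n(0)$, and $p_n(0)$ is nonincreasing
in $n$. The letters $c,C$ denote positive constants which depend only on $K$,
unless another dependence is indicated.

Let $g_{xy}=g_{yx}$ be independent standard normal variables, one for each
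pair of distinct sites. We denote by $\la\cdot\ra$ the Gibbs average on
$\{-1,1\}^\T$ with weights
$$
Z^{-1}\exp\Big(\beta\sum_{\{x,y\}}\sqrt{p_{xy}}\;g_{xy}\sigma_x\sigma_y\Big),
$$
and by $E$ the expectation over $g$. The two-point function, the
susceptibility and the link overlap are
$$
G(x)=E\la\sigma_0\sigma_x\ra^2,\qquad \chi=\sum_xG(x),\qquad
\Theta=\sum_xp(x)G(x).
$$
Throughout, $t=\beta^2\leq1$ and $\eps=1-t$. The uniform law $p=1/N$ gives the
SK model, for which the following is known \cite{Tal,DH}.

\medskip
\noindent\textbf{Theorem (Talagrand; Du and Huang)} {\em In the SK model,
$\eps\chi\to1$ if $N^{1/3}\eps\to\infty$, while
$cN^{1/3}\leq\chi\leq CN^{1/3}$ at $\beta=1$.}

\medskip
\noindent We do not use this theorem, nor any random matrix theory.

\section{Main Results}

Define the Ginzburg scale
$$
\eps_*=\max\big\{W^{-2d/(6-d)},\,N^{-1/3}\big\}.
$$

\begin{Th}\label{main}
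Let $d\leq3$ and $W\to\infty$. Let $L\geq W$, $\beta<1$ and $p$ depend on $W$
in any way, with $K$ fixed. Then
\begin{enumerate}
\item[(i)] $\eps\chi\to1$ if and only if $\eps/\eps_*\to\infty$;
\item[(ii)] $\eps\chi\to0$ if and only if $\eps/\eps_*\to0$.
\end{enumerate}
\end{Th}

\begin{RMQ}{\em
Lemma \ref{corr} below gives $G\leq(I-tP)^{-1}\delta_0$ pointwise. So (i) also
says exactly when $G$ is asymptotic in $\ell^1$ to the mean-field propagator.}
\end{RMQ}

The lower bounds are quantitative, and one of them extends to $\beta=1$.

\begin{Th}\label{lower}
For $d\leq3$ and $\beta<1$ we have
$$
1-C(\eps_*/\eps)^{3/10}\leq\eps\chi\leq1 .
$$
Moreover $\chi\geq c/(\eps+\eps_*)$ for all $\beta\leq1$.
\end{Th}

In dimension one the critical region is visible at leading order in the link
overlap. Mean-field theory predicts that $\Theta$ grows like
$(W\sqrt\eps)^{-1}+(N\eps)^{-1}$. In fact it levels off.

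\begin{Th}\label{plateau}
Let $d=1$, $W\geq C$ and $\eps_*^{5/4}\leq\eps\leq\eps_*$. Then
$$
c\big(W^{-4/5}+N^{-2/3}\big)\leq\Theta\leq C\big(W^{-4/5}+N^{-2/3}\big).
$$
\end{Th}

\noindent\textbf{Examples}. Let $p$ be the law modulo $L$ of the difference of
two independent uniform points of $\{1,\dots,W\}^d$. Then $\hat p\geq0$, and
\eqref{H} follows by Fourier inversion from
$1-CW^2|k|^2\leq\hat p(k)\leq\prod_i(1+cW^2k_i^2)^{-1}$, valid for
$k\in[-\pi,\pi]^d$. In a large volume the critical region has width
$$
W^{-2/5}\quad(d=1),\qquad W^{-1}\quad(d=2),\qquad W^{-2}\quad(d=3).
$$
The choice $W=L$ is the SK model. The SK width $N^{-1/3}$ persists exactly
down to ranges of order $L^{1-d/6}$. This is also the threshold for edge
universality of random band matrices, found by Sodin \cite{Sod} for $d=1$ and
by Liu and Zou \cite{LZ} for $d\leq3$.

\begin{RMQ}{\em
We do not prove a matching upper bound $\chi\leq C/\eps_*$ at $\beta=1$, and
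we make no claim about the existence of a phase transition at fixed $W$.}
\end{RMQ}

We now state the lemmas used in the proofs. The first is
\cite[Theorem 4.1]{BL}; it contains the Gaussian Poincar\'e inequality.

\begin{Lem}[Brascamp and Lieb]\label{BL}
Let $\mu$ be a probability on $\R^n$ with density proportional to $e^{-U}$,
where $U$ is smooth and $\nabla^2U\succeq I$. If $f$ is smooth,
$f,\nabla f\in L^2(\mu)$ and $\int f\,d\mu=0$, then
$\int f^2d\mu\leq\int\nabla f\cdot(\nabla^2U)^{-1}\nabla f\,d\mu$.
\end{Lem}

Let $\sigma^1,\sigma^2,\dots$ be replicas, that is, independent samples from
the Gibbs measure. Put $\nu=E\la\cdot\ra$ and let $\|\cdot\|_s$ be the norm of
$L^s(\nu)$. Write
$$
q_x^{ab}=\sigma_x^a\sigma_x^b,\qquad q^{ab}(f)=\sum_xf(x)q_x^{ab},\qquad
R_x^{ab}=\sum_yp_{xy}q_y^{ab}.
$$
The superscript $12$ may be omitted. For $t<1$ set $G_0=(I-tP)^{-1}$ and
$$
\gamma_n^2=p_n\cdot G_0p_n=\sum_{i\geq0}t^ip_{2n+i}(0),\qquad M=\frac1\eps,
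$$
$$
\rho=\Big(\frac{M}{V_M}\Big)^{1/2},\qquad\lambda=M\rho,\qquad
h_n=\rho\Big(\frac Mn\Big)^{1/4}.
$$
Since $d\leq3$, we have $1\leq V_m/V_n\leq(m/n)^{3/2}$ for $n\leq m$.
Summing \eqref{H} therefore gives
\begin{equation}\label{scales}
n/V_n\leq h_n^2,\qquad c\rho\leq\gamma_n\leq Ch_n,\qquad
1/V_n\leq C\gamma_n^2\qquad(1\leq n\leq M).
\end{equation}
Also $\lambda=1$ at $\eps=\eps_*$, so that
\begin{equation}\label{lambda}
\lambda^2\ \text{lies between}\ (\eps_*/\eps)^{3/2}\ \text{and}\
(\eps_*/\eps)^3 .
\end{equation}

The next two lemmas combine Lemma \ref{BL}, applied to the disorder, with
gauge symmetry. Arguments of this kind appear in \cite{EAd,Loc,Dys}, and an
identity for the edges at one SK spin, with remainders of fixed sign, is in
\cite{Tie}. Lemma \ref{mono} is a case of the concavity of the free energy in
the variances proved in \cite{Loc}; we include a short proof.

\begin{Lem}\label{corr}
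The function $\Delta=\delta_0+tPG-G$ is nonnegative and
$\sum_x\Delta(x)=1-\eps\chi$. Moreover $\chi\leq1/p(0)$ and
$\sum_xG(x)^2\leq7$. If $t<1$, then for every $f\geq0$ and $s\geq1$,
\begin{equation}\label{wick}
\|q(f)\|_s\leq C\sqrt s\,(f\cdot G_0f)^{1/2}.
\end{equation}
\end{Lem}

\begin{Lem}\label{mono}
The link overlap $\Theta$ is nondecreasing in $t$.
\end{Lem}

The following is a second-order form of Talagrand's cavity expansion
\cite[Section 1.6]{Tal}. We abbreviate $\|\cdot\|_*=\|\cdot\|_{16/15}$.

\begin{Lem}\label{cavity}
Assume $t<1$ and $r:=\gamma_1\leq1$, and fix $x\in\T$.

(a) If $\Phi$ is a function of $n$ replicas which does not involve the spins
at $x$, and $J\subset\{1,\dots,n\}$ has $2k$ elements, then
$|\nu(\Phi\prod_{a\in J}\sigma_x^a)|\leq C_nr^k\|\Phi\|_*$.

(b) Let $F$ be a $C^2$ function of $(q_y^{12},q_y^{13},q_y^{23})_{y\in\T}$,
regarded as free real variables. Let $F'$ be the largest modulus of its
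derivatives $\partial_x^{ab}F$ in the three variables at $x$. Let $F''$ be the
largest modulus of its second derivatives in these variables, as they range
over $[-1,1]^3$. There are numerical constants $\alpha_l$ such that
$$
\nu\big((q_x-tR_x)F\big)=\nu(\partial_x^{12}F)
+t^2\sum_{l=3}^7\alpha_l\,\nu(R_x^{1l}R_x^{2l}F)+O(\mathcal E),
$$
where $\mathcal E=r^3\|F\|_*+r\|F'\|_*+\|F''\|_*$.
\end{Lem}

The last two lemmas are the main steps. The first shows that the defect
$\Delta$ is small outside the critical region. In dimension three, H\"older's
inequality applied to the quadratic term of Lemma \ref{cavity} only reaches
$\eps\gg W^{-3/2}$. We obtain the missing cancellation by an induction over
scales.

\begin{Lem}\label{defect}
There is $\lambda_0\in(0,1]$, depending only on $K$, such that if
$\lambda\leq\lambda_0$, then $\max_x(P^i\Delta)(x)\leq Ch_{i\wedge M}^3$ for
every integer $i\geq1$.
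\end{Lem}

The second produces the cubic nonlinearity inside the critical region. It
comes from the Poincar\'e inequality, with a resolvent of the spin correlation
matrix as a weight.

\begin{Lem}\label{cubic}
Let $\delta,\theta>0$. Assume $2\leq M\leq W^4$ and $\gamma_1\leq1$. For every
integer $1\leq m\leq M$,
$$
(P^{2m}G)(0)\leq C\sqrt{\frac{(\theta+\eps)\kappa}{V_m}}
+\frac{C\kappa}{\theta V_m},
$$
where $\kappa=1-\eps\chi+C_\delta W^\delta M\gamma_1^2(1+\gamma_m^2/\theta^2)$.
\end{Lem}

\section{Proofs}

We first record two consequences of Lemma \ref{corr}. For $t<1$ we have
$G=G_0(\delta_0-\Delta)$, hence
\begin{equation}\label{expand}
(P^nG)(0)=\sum_{i\geq0}t^i\big[p_{n+i}(0)-(P^{n+i}\Delta)(0)\big].
\end{equation}
For $t\leq1$, iteration of $G\leq\delta_0+PG$ gives
\begin{equation}\label{sub}
\Theta\leq\sum_{1\leq i<n}p_i(0)+(P^nG)(0).
\end{equation}

\pf{Theorem \ref{main}} Theorem \ref{lower}, proved independently below, gives
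the ``if'' part of (i) and the ``only if'' part of (ii). By \eqref{lambda}, it
remains to consider sequences with $\lambda\geq c_0>0$. We must show that
$\eps\chi$ does not tend to $1$, and that it tends to $0$ if
$\lambda\to\infty$.

Put $D=W^d$ and $m=\lfloor M\rfloor$. Note that $M^3\geq c_0^2D\to\infty$.
Since $\Delta\geq0$, we have $(P^j\Delta)(0)\leq p_j(0)(1-\eps\chi)$. Thus
\eqref{expand} and \eqref{scales} yield
\begin{equation}\label{link}
(P^{2m}G)(0)\geq\eps\chi\,\gamma_m^2\geq c\,\eps\chi\,\rho^2 .
\end{equation}
If $M\geq D^{5/4}$, then $\eps\chi\leq\eps/p(0)\leq CD^{-1/4}$. If
$\rho\geq D^{-1/8}$, the same bound follows from \eqref{link}, because
$(P^{2m}G)(0)\leq(7p_{4m}(0))^{1/2}\leq CD^{-1/2}$ by the Cauchy--Schwarz
inequality. Passing to subsequences, we may therefore assume that
$M\leq D^{5/4}$ and $\rho\leq D^{-1/8}$.

From $1/V_i\leq1/N+1/(Di^{d/2})$ we get
\begin{equation}\label{gamma1}
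\gamma_1^2\leq C\rho^2\quad(d=1),\qquad
\gamma_1^2\leq C\Big(\rho^2+\frac{\log M}{D}\Big)\quad(d=2,3).
\end{equation}
Also $\rho^2\geq M^{-1/2}/D\geq D^{-13/8}$. Hence $\gamma_1\to0$ and
$\gamma_1^2/\rho\leq CD^{-1/8}$. Apply Lemma \ref{cubic} with $\theta=\rho$
and $\delta=1/16$. Since $\gamma_m\leq C\rho$,
$$
\frac\kappa\lambda=\frac{1-\eps\chi}{\lambda}
+O\Big(\frac{W^{\delta}\gamma_1^2}{\rho}\Big)
=\frac{1-\eps\chi}{\lambda}+o(1).
$$
Using $\eps=\rho/\lambda$, $1/V_M=\rho^3/\lambda$ and \eqref{link}, we obtain
$$
\eps\chi\leq C\sqrt{(1+1/c_0)\,\kappa/\lambda}+C\kappa/\lambda .
$$
If $\lambda\to\infty$, the right side tends to $0$. If $\eps\chi\to1$, it also
tends to $0$, which is a contradiction. \fin

\pf{Theorem \ref{lower}} Lemma \ref{corr} gives $\eps\chi\leq1$. For the first
lower bound we may assume $\lambda\leq\lambda_0$. Since $0\leq\hat p\leq1$,
$$
p_n(0)-p_{n+i}(0)\leq\frac iN\sum_k\hat p(k)^n(1-\hat p(k))
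\leq\frac{Ci}{n}\,p_{\lceil n/2\rceil}(0)\leq\frac{Ci}{n}\,p_n(0).
$$
For $n\geq M$, \eqref{expand} and Lemma \ref{defect} now give
$$
p_n(0)\chi\geq(P^nG)(0)\geq p_n(0)(M-CM^2/n)-CM\rho^3 .
$$
As $\rho^3V_M=\lambda$, it follows that
$\eps\chi\geq1-CM/n-C\lambda(n/M)^{3/2}$. The choice
$n=\lceil M\lambda^{-2/5}\rceil$ gives $\eps\chi\geq1-C\lambda^{2/5}$, and
\eqref{lambda} yields the first assertion.

Let $\eps_0=K_1\eps_*$, with $K_1$ a large constant. For $\eps\geq\eps_0$ we
have just shown that $\chi\geq1/(2\eps)$. Suppose $\eps<\eps_0$. Since
$\chi\geq1$, we may assume that $\eps_0$ is smaller than any given constant.
In the rest of this proof $M,\rho,\lambda,h_i$ refer to $t_0=1-\eps_0$.
Lemma \ref{mono}, \eqref{expand} and Lemma \ref{defect} give
\begin{equation}\label{theta}
\Theta(t)\geq\Theta(t_0)\geq\sum_{i\geq1}t_0^{i-1}p_i(0)-C\lambda\rho^2,
\end{equation}
because $\sum_it_0^{i-1}h_{i\wedge M}^3\leq CM\rho^3$. Let $n\leq M/2$. The
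terms with $i\geq n$ contribute at least $c\rho^2$ to the sum in
\eqref{theta}. By \eqref{scales},
$$
\sum_{1\leq i<n}(1-t_0^{i-1})p_i(0)\leq\frac CM\sum_{1\leq i<n}h_i^2
\leq C\rho^2\sqrt{n/M}.
$$
Comparing \eqref{theta} with \eqref{sub}, we find that at parameter $t$,
$$
p_n(0)\chi\geq(P^nG)(0)\geq\big(c-C\sqrt{n/M}-C\lambda\big)\rho^2 .
$$
These constants do not depend on $K_1$. Choose $K_1$ large, so that $\lambda$
is small, and take for $n$ the integer part of a small constant times $M$.
Then $\chi\geq c\rho^2V_n\geq cM=c/(K_1\eps_*)$. \fin

\pf{Theorem \ref{plateau}} We must show that $\Theta$ is of order $\eps_*^2$.
The lower bound follows from \eqref{theta}. For the upper bound take
$m=\lfloor1/\eps_*\rfloor$ and $\theta=\eps_*$, so that $V_m$ is of order
$\eps_*^{-3}$. By \eqref{gamma1}, $\gamma_m^2\leq\gamma_1^2\leq CM\eps_*^3$.
Since $M\leq\eps_*^{-5/4}$ and $W^{-2/5}\leq\eps_*\leq W^{-1/3}$, Lemma
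\ref{cubic} applies with $\delta=1/12$, and
$\kappa\leq1+CW^{\delta}M^3\eps_*^4\leq C$. Hence
$(P^{2m}G)(0)\leq C\eps_*^2$. In dimension one,
$\sum_{1\leq i<2m}p_i(0)\leq Cm/V_m\leq C\eps_*^2$. Now use \eqref{sub}. \fin

\pf{Lemma \ref{corr}} For $S\subset\T$ put $\sigma_S=\prod_{y\in S}\sigma_y$
and $G[S]=E\la\sigma_S\ra^2$. Let $x\in S$, and fix all couplings except
$g=(g_{xy})_{y\neq x}$. Let $\Gamma$ be the Gibbs covariance matrix of the
vector $\xi=(\sqrt{tp_{xy}}\,\sigma_x\sigma_y)_{y\neq x}$, which satisfies
$|\xi|\leq1$. Put
$$
a=\la\sigma_S\ra,\qquad b=\la\sigma_S\xi\ra,\qquad b'=\nabla a=b-a\la\xi\ra .
$$
Flipping $\sigma_x$ shows that $Z$ is even in $g$ and $a$ is odd. Apply Lemma
\ref{BL} to the function $Za$, whose gradient is $Zb$, with
$U=|g|^2/2+2\log Z$. Since $\nabla^2U=I+2\Gamma$, we get
$$
Ea^2\leq E\big[b\cdot(I+2\Gamma)^{-1}b\big].
$$
The Cauchy--Schwarz inequality gives $\Gamma\succeq b'b'^{\top}$, and in
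particular $|b'|\leq1$. Hence $Ea^2\leq E|b|^2-\frac23E(b\cdot b')^2$. The
Gaussian Poincar\'e inequality gives $Ea^2\leq E|b'|^2$. Since
$2b\cdot b'\geq|b|^2+|b'|^2-a^2$, we deduce that
$E(b\cdot b')\geq\frac12Ea^2$. Therefore
\begin{equation}\label{simon}
G[S]+\tfrac16G[S]^2\leq t\sum_{y\neq x}p_{xy}\,G[S\triangle\{x,y\}].
\end{equation}
With $S=\{0,x\}$ this reads $\Delta(x)\geq tp(0)G(x)+G(x)^2/6$ for $x\neq0$.
Also $\Delta(0)=t\Theta\geq tp(0)$, and $\sum_x\Delta(x)=1-\eps\chi$ by
definition. This proves all the claims except \eqref{wick}.

Fix $y_1,\dots,y_{2k-1}$ and put $u(x)=\nu(q_x\prod_iq_{y_i})\geq0$. Using
\eqref{simon} away from the points $y_i$, we have
$$
u\leq tPu+\sum_i\nu\Big(\prod_{j\neq i}q_{y_j}\Big)\delta_{y_i}.
$$
Apply $G_0$, which preserves positivity, and sum against $f(x)\prod_if(y_i)$.
This gives $\nu(q(f)^{2k})\leq(2k-1)(f\cdot G_0f)\,\nu(q(f)^{2k-2})$, and
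\eqref{wick} follows. \fin

\pf{Lemma \ref{mono}} Now let $g$ and $\xi=(\sqrt{tp_{xy}}\,\sigma_x\sigma_y)$
be indexed by all pairs. Put $b=\la\xi\ra=\nabla\log Z$ and $\Gamma=\nabla b$.
As $\tr\Gamma+|b|^2$ is constant, the Laplacian of $|b|^2$ in $g$ is
$2\tr\Gamma^2-4\,b\cdot\Gamma b$. By Gaussian integration by parts,
$\Theta'(t)$ is a positive multiple of its expectation.

Fix $\sigma^1,\sigma^2$, with corresponding vectors $\xi^1,\xi^2$. The map
$g_{xy}\mapsto q_xq_yg_{xy}$ preserves
$U=|g|^2/2+2\log Z-g\cdot(\xi^1+\xi^2)$ and changes the sign of
$f=(\xi^1-\xi^2)\cdot b$. Apply Lemma \ref{BL}, use
$\Gamma(I+2\Gamma)^{-1}\Gamma\preceq\Gamma/2$, and sum the unnormalized
inequalities over $\sigma^1,\sigma^2$. We obtain
$$
2E[b\cdot\Gamma b]=\nu(f^2)
\leq\tfrac12\nu\big((\xi^1-\xi^2)\cdot\Gamma(\xi^1-\xi^2)\big)=E\tr\Gamma^2,
$$
so $\Theta'(t)\geq0$. \fin

\pf{Lemma \ref{cavity}} For $\tau\in[0,1]$, define $\nu_\tau$ by multiplying
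the couplings at $x$ by $\sqrt\tau$. Put
$\tilde R^{ab}=R_x^{ab}-p(0)q_x^{ab}$ and $u^{ab}=tq_x^{ab}\tilde R^{ab}$.
For a function $\Phi$ of $n$ replicas, Gaussian integration by parts gives
$$
\frac{d}{d\tau}\nu_\tau(\Phi)=\nu_\tau\Big(\Phi\Big[\sum_{a<b\leq n}u^{ab}
-n\sum_{a\leq n}u^{a,n+1}+\frac{n(n+1)}2u^{n+1,n+2}\Big]\Big).
$$
Since $|u^{ab}|\leq1$, Gronwall's lemma gives
$\nu_\tau(|\Phi|)\leq C_n\nu(|\Phi|)$. By \eqref{wick},
$\|\tilde R^{ab}\|_s\leq C_sr$. Hence, if $\Pi$ is a product of $i$ factors
$\tilde R^{ab}$, H\"older's inequality yields
\begin{equation}\label{deriv}
\Big|\frac{d^j}{d\tau^j}\nu_\tau(\Pi\Phi)\Big|\leq C_{n,i,j}\,r^{i+j}\|\Phi\|_* .
\end{equation}
Under $\nu_0$ the spins at $x$ are independent uniform signs, independent of
all other spins. In (a), at least $k$ factors $u^{ab}$ are needed to cancel
the $2k$ signs. So the derivatives of order less than $k$ vanish at $\tau=0$,
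and Taylor's formula proves (a).

For (b), let $F_0$ and $F_{ab}$ be $F$ and $\partial_x^{ab}F$ with the three
variables at $x$ set to zero. Then $F=F_0+\sum q_x^{ab}F_{ab}+O(F'')$ and
$F_{ab}=\partial_x^{ab}F+O(F'')$. Applying (a) to $F_{13}$ and $F_{23}$ gives
$$
\nu(q_xF)=\nu(q_xF_0)+\nu(\partial_x^{12}F)+O(\mathcal E).
$$
Expand $\nu_\tau(q_xF_0)$ to second order. At $\tau=0$ only $u^{12}$ survives
in the first derivative, and only the products $u^{1l}u^{2l}$ with
$3\leq l\leq7$ survive in the second. Thus
$$
\nu(q_xF_0)=t\nu_0(\tilde R^{12}F_0)
+t^2\sum_l\alpha_l\nu_0(\tilde R^{1l}\tilde R^{2l}F_0)+O(\mathcal E).
$$
By \eqref{deriv} we may replace $\nu_0$ by $\nu$ at a cost $O(\mathcal E)$;
for the first term, note that its derivative vanishes at $\tau=0$. Replacing
$F_0$ by $F$ costs at most $Cr\|F-F_0\|_*=O(\mathcal E)$. Finally
$p(0)\leq Cr^2$, so replacing $\tilde R$ by $R_x$ costs at most
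$Cr^2|\nu(q_xF)|+Cr^3\|F\|_*$. This is $O(\mathcal E)$ by (a) applied to
$F_0$. \fin

\pf{Lemma \ref{defect}} We have $h_1\leq\lambda\leq1$, and $\gamma_1\leq1$ if
$\lambda_0$ is small. From $M\rho\leq1$ and \eqref{scales},
\begin{equation}\label{small}
h_1^2\leq h_n,\qquad h_1^3\leq h_n^2,\qquad h_1/V_n\leq h_n^3
\qquad(1\leq n\leq M).
\end{equation}
In this proof $m$ and $n$ are powers of two in $[1,M]$. Define
$$
Q_m=\sum_zp_m(z)R_z^{12}R_z^{13},\qquad
\frac1{s_m}=\frac18+\frac18\Big(\frac mM\Big)^{1/4},
$$
so that $4\leq s_m\leq8$. We claim that, for a constant $C_0\geq1$,
\begin{equation}\label{Q}
\|Q_m\|_{s_m}\leq C_0h_m^2 .
\end{equation}
Assume this for all $n<m$. The constants $C$ in the induction step will not
depend on $C_0$. Write $Q=Q_m$, $s=s_m$, $y=\|Q\|_s$ and $\phi(v)=v|v|^{s-2}$.
We may suppose $y\geq h_m^2$.

Put $S_n^{ab}(z)=t^{n-1}(P^nq^{ab})(z)$, so that $S_1=R$. By \eqref{wick},
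$\|S_n(z)\|_k\leq C\sqrt k\,h_n$. Telescope the products $S_n^{12}S_n^{13}$
and use the symmetry of $Q$ in replicas $2$ and $3$. This gives
\begin{equation}\label{tele}
y^s=\sum_zp_m(z)\Big\{\nu\big(S_m^{12}(z)S_m^{13}(z)\phi(Q)\big)
+\sum_{n<m}\nu\big((S_n^{12}-S_{2n}^{12})(z)\,F\big)\Big\},
\end{equation}
where $F=X\phi(Q)$ and $X=(S_n^{13}+S_{2n}^{13})(z)$. The first term in braces
is at most $Ch_m^2y^{s-1}$. Fix $n$ and $z$. Then
$$
(S_n^{12}-S_{2n}^{12})(z)=\sum_xa(x)(q_x-tR_x),\qquad
a=\sum_{i=n}^{2n-1}t^{i-1}p_i(\cdot-z).
$$
We apply Lemma \ref{cavity}(b) at each $x$, and sum its three terms against
$a$, whose total mass is at most $n$.

{\em The derivative term}. We have
$\sum_xa(x)\partial_x^{12}F=X\phi'(Q)\,q^{13}(f)$, where $f=P(p_m\,Pa)$ and
the product is pointwise. Since $0\leq f\leq CP^2a/V_m$, we get
$(f\cdot G_0f)^{1/2}\leq Cnh_n/V_m$. By \eqref{wick} and H\"older's
inequality, this term is at most $Cnh_n^2V_m^{-1}y^{s-2}$.

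{\em The quadratic term}. Up to relabelling of replicas,
$\sum_xa(x)R_x^{1l}R_x^{2l}$ is a nonnegative combination of translates of
$Q_n$ with total weight at most $n$. Its $L^{s_n}$ norm is thus at most
$C_0nh_n^2$. Use H\"older's inequality with exponents $s_n$, $s/(s-1)$ and
$k$, where $1/k=1/s-1/s_n\geq c(m/M)^{1/4}$. This term is at most
$CC_0nh_n^3(M/m)^{1/8}y^{s-1}$.

{\em The error term}. Let the three variables at $x$ range over $[-1,1]^3$.
The first derivatives of $X$ are $O(1/V_n)$. Those of $Q$ are bounded by
$$
\frac{C}{V_m}\Big(p(0)+\sum_{z'}p_{xz'}\big(|R_{z'}^{12}|+|R_{z'}^{13}|\big)\Big),
$$
whose $L^k$ norm is at most $C_kh_1/V_m$. The second derivatives of $Q$ are
$O(h_1^2/V_m)$. Since $1/V_n\leq h_n^2$ and $1/V_m\leq y$, the suprema of
$|X|$ and $|Q|$ over the cube have norms at most $C_kh_n$ in $L^k$ and $Cy$ in
$L^s$, respectively. As $s\leq8$, H\"older's inequality gives
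$\|F\|_*\leq Ch_ny^{s-1}$ and
$$
\|F'\|_*\leq C\Big(\frac{y^{s-1}}{V_n}+\frac{h_1h_ny^{s-2}}{V_m}\Big),\qquad
\|F''\|_*\leq\frac{Ch_1^2h_ny^{s-2}}{V_m}.
$$
By \eqref{small}, $\mathcal E\leq C(h_n^3y^{s-1}+h_n^2V_m^{-1}y^{s-2})$. After
multiplication by $n$, this is dominated by the two previous bounds.

The sequences $nh_n^2$ and $nh_n^3$ are proportional to $n^{1/2}$ and
$n^{1/4}$. Their dyadic sums over $n<m$ are therefore at most $Cmh_m^2$ and
$Cmh_m^3$. Also $m/V_m\leq h_m^2\leq y$ and $mh_m=\lambda(m/M)^{3/4}$. So
\eqref{tele} gives
$$
y\leq C_1(1+C_0\lambda)h_m^2,
$$
with $C_1\geq1$ independent of $C_0$. Taking $C_0=2C_1$ and
$\lambda_0\leq1/C_0$ proves \eqref{Q}.

Finally apply Lemma \ref{cavity}(b) to $F=q(p_n)$. The left side equals
$p_n(x)-(P^n\Delta)(x)$, and $\partial_x^{12}F=p_n(x)$. Moreover
$\mathcal E\leq Ch_n^3$ by \eqref{small}. Hence
$$
(P^n\Delta)(x)=-t^2\sum_l\alpha_l\,\nu\big(R_x^{1l}R_x^{2l}\,q(p_n)\big)+O(h_n^3).
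$$
For $n=1$ this gives $P\Delta\leq Ch_1^3$. For general $n$, apply $P^n$ in the
variable $x$ and use \eqref{Q} to get $P^{2n}\Delta\leq Ch_n^3$. The lemma
follows because $P$ contracts the supremum norm. \fin

\pf{Lemma \ref{cubic}} Put $w=p_m$, and let
$\hat\sigma=(\sqrt{w_y}\,\sigma_y)_{y\in\T}$, a unit vector. Define
$$
\Sigma_{xy}=\la\sigma_x\sigma_y\ra,\qquad f_x=\la\sigma_x\hat\sigma\ra,\qquad
B=\la\hat\sigma\hat\sigma^\top\ra,\qquad A=(I+B/\theta)^{-1}.
$$
Then
$$
\sum_xw_xf_xf_x^\top=B^2,\qquad E|f_x|^2=(P^mG)(x),\qquad
E\tr B^2=(P^{2m}G)(0).
$$
For a matrix $H\succeq0$ put
$T(H)=\sum_{x,y}p_{xy}\Sigma_{xy}\,f_x\cdot Hf_y$. This is nonnegative by the
Schur product theorem.

{\em The weighted Poincar\'e inequality}. Let $v_x=A^{1/2}f_x$, and let $O$
flip the sign of the coordinate $x$. Changing the signs of all couplings at
$x$ sends $B$ to $OBO$, $f_x$ to $-Of_x$, and $v_x$ to $-Ov_x$. So every
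coordinate of $v_x$ other than the $x$-th is odd in these couplings.

The $x$-th coordinate vanishes if $w_x=0$. Otherwise it equals
$(A^{1/2}B)_{xx}/\sqrt{w_x}$, which lies in $[0,\sqrt{w_x}\,]$ because
$0\preceq A^{1/2}B\preceq B$. The Gaussian Poincar\'e inequality in the
couplings at $x$ therefore gives
\begin{equation}\label{poinc}
E|v_x|^2\leq w_x+t\sum_yp_{xy}E|\partial_{xy}v_x|^2 .
\end{equation}
Here $\partial_{xy}$ is the derivative with respect to the coefficient of
$\sigma_x\sigma_y$ in the exponent, and $\partial_{xx}=0$. For all $x,y$,
including $x=y$,
$$
\partial_{xy}v_x=v_y+e_{xy},\qquad
e_{xy}=-\Sigma_{xy}v_x+(\partial_{xy}A^{1/2})f_x,
$$
$$
\partial_{xy}A=-\theta^{-1}A(\partial_{xy}B)A,\qquad
\partial_{xy}B=\la\sigma_x\sigma_y\hat\sigma\hat\sigma^\top\ra-\Sigma_{xy}B .
$$
Put $\psi_x=\sigma_x\,\hat\sigma\cdot Af_x$. Symmetrizing in $x,y$ and using
$ABA/\theta=A-A^2$, we find
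\begin{align*}
2\sum_{x,y}p_{xy}\,v_y\cdot e_{xy}
&=-2T(A)+\sum_{x,y}p_{xy}\,f_y\cdot(\partial_{xy}A)f_x\\
&=-T(A+A^2)-\theta^{-1}\la\psi\cdot P\psi\ra .
\end{align*}
The function $z\mapsto(1+z/\theta)^{-1/2}$ is $\theta^{-1}$-Lipschitz on
$[0,\infty)$. The divided difference formula thus gives
$\|\partial_{xy}A^{1/2}\|_{HS}\leq\theta^{-1}\|\partial_{xy}B\|_{HS}$ in
Hilbert--Schmidt norm. Hence $\sum_{x,y}p_{xy}E|e_{xy}|^2\leq2\mathcal R$, where
$$
\mathcal R=\sum_xE\big[|f_x|^2(U_x+\theta^{-2}Y_x)\big],
$$
$$
U_x=\sum_yp_{xy}\Sigma_{xy}^2,\qquad
Y_x=\sum_yp_{xy}\|\partial_{xy}B\|_{HS}^2 .
$$
Sum \eqref{poinc} over $x$, and then repeat the computation with the constant
matrix $I$ in place of $A$. We obtain
\begin{align}
\eps\sum_xE[f_x\cdot Af_x]+t\theta^{-1}E\la\psi\cdot P\psi\ra
&\leq1+2\mathcal R,\label{one}\\
\eps\chi+2t\,ET(I)&\leq1+2\mathcal R.\label{two}
\end{align}

{\em The bound on $\tr B^2$}. Let $\kappa_0=1-\eps\chi+2\mathcal R$. Since
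$t\geq1/2$, \eqref{two} gives $ET(I)\leq\kappa_0$. The matrix
$J_{xy}=E[\Sigma_{xy}(\Sigma^2)_{xy}]$ is positive semidefinite and
translation invariant. Consequently
$$
\sum_xE[f_x\cdot Bf_x]=(P^{2m}J)_{00}\leq(PJ)_{00}=ET(I)\leq\kappa_0 .
$$
As $A\succeq I-B/\theta$, \eqref{one} now gives
$E\la\psi\cdot P\psi\ra\leq2(\theta+\eps)\kappa_0$.

For any vector $u$, the Cauchy--Schwarz inequality gives
$(w\cdot u)^2\leq p_{2m-1}(0)\,u\cdot Pu$. Thus $P\succeq cV_mww^\top$. The
Schur product theorem and Jensen's inequality then yield
$$
T(I)\geq cV_m\tr B^3,\qquad
\la\psi\cdot P\psi\ra\geq cV_m\la w\cdot\psi\ra^2=cV_m(\tr AB^2)^2 .
$$
Since $\tr B^2\leq\tr AB^2+\theta^{-1}\tr B^3$, the asserted inequality holds
with $\kappa_0$ in place of $\kappa$.

{\em The remainder}. Put $\bar R=q(w)$. Then $U_x=\la q_xR_x\ra$ and
$$
Y_x\leq2\la q_xR_x\bar R^2\ra+2U_x\la\bar R^2\ra .
$$
Let $k$ be even. For a polynomial $\Phi$ in $q$, let $\Phi_0$ be obtained by
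setting $q_x=0$. Lemma \ref{cavity}(a), applied to $k$ disjoint pairs of
replicas, gives
$$
\|\la q_x\Phi\ra\|_k\leq C_k\gamma_1\|\Phi_0\|_{2k}+\|\Phi-\Phi_0\|_k .
$$
Take $\Phi=R_x$ and $\Phi=R_x\bar R^2$. Using \eqref{wick},
$p(0)\leq C\gamma_1^2$ and $w_x\leq C\gamma_m^2\leq C\gamma_1\gamma_m$, we get
$\|U_x\|_k\leq C_k\gamma_1^2$ and $\|Y_x\|_k\leq C_k\gamma_1^2\gamma_m^2$.
As $|f_x|\leq1$, H\"older's inequality gives
$$
\mathcal R\leq C_k\gamma_1^2(1+\gamma_m^2/\theta^2)\sum_x(P^mG)(x)^{1-1/k}.
$$
Let $\omega(x)=(1+|x|_\infty/(WM))^4$. We have $P^mG\leq\sum_it^ip_{m+i}$, and
$p_j$ is supported in $\{|x|_\infty\leq jW\}$. Therefore
$\sum_x\omega(x)(P^mG)(x)\leq CM$, while $\sum_x1/\omega(x)\leq C(WM)^3$.
H\"older's inequality once more gives
$$
\sum_x(P^mG)(x)^{1-1/k}\leq CM(WM)^{3/k}\leq CMW^{15/k}.
$$
Choosing $k\geq15/\delta$ shows that $\kappa_0\leq\kappa$. \fin

\end{document}
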